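\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fB}{\mathfrak B}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\ran}{Ran}

\begin{document}
\title[Embedded eigenvalues of two-electron atoms]{Escaping autoionization: Embedded eigenvalues of two-electron atoms}
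\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81V45, 35P25, 47A55}

\begin{abstract}
Doubly excited states of an atom are expected to autoionize unless a symmetry forbids it. We prove that there are exceptions, with purely Coulomb forces. For a sequence of nuclear charges decreasing geometrically to $1$, the two-electron atom has eigenvalues of type ${}^1S$ embedded in the ${}^1S$ continuum. The same holds for ${}^3S$, and for all nuclear masses outside an explicit discrete set. The proof uses an analytic family of generalized eigenfunctions at the second threshold and needs no hypothesis of Golden Rule type. We also show that for every large charge, in particular for every large integer, there is a nuclear mass at which the $2s2p\,{}^3P^o$ resonance is an eigenvalue.
\end{abstract}
\maketitle

\section{Introduction}
An atom with two excited electrons normally decays by ejecting one of them. The simplest model has a fixed nucleus of charge $Z>0$, and its Hamiltonian is
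\begin{equation}\label{helium}
\mathsf H_Z=-\frac12\Delta_1-\frac12\Delta_2-\frac Z{\abs{x_1}}-\frac Z{\abs{x_2}}+\frac1{\abs{x_1-x_2}}
\end{equation}
on $L^2(\R^6)$. The essential spectrum is $[-Z^2/2,\infty)$, and the negative thresholds are $-Z^2/(2n^2)$. Without the last term of \eqref{helium} there are infinitely many embedded eigenvalues. Simon \cite{simon} showed, using the dilation method of Balslev and Combes \cite{bc}, that the repulsion turns such an eigenvalue into a resonance for large $Z$, provided the matrix element in Fermi's Golden Rule is nonzero. See also \cite[\S XII.6]{rs}.

Some eigenvalues survive for a simple reason. The operator commutes with $O(3)$ and with the exchange of the electrons. On states of angular momentum $\ell$ and parity $(-1)^{\ell+1}$ the essential spectrum begins only at $-Z^2/8$, so the eigenvalues of this type below $-Z^2/8$ are isolated within their own symmetry sector, see \cite{arv}. We call them protected by symmetry. This paper answers the question whether an atomic Hamiltonian can have an embedded eigenvalue that is \emph{not} protected in this way.

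The existence of bound states in the continuum of atoms was raised in 1975 by Stillinger and Herrick \cite{sh}. They extended the construction of von Neumann and Wigner \cite{vnw} and exhibited a doubly excited model atom of infinite lifetime, with an interaction designed for the purpose. The general theory points towards absence. Agmon, Herbst and Skibsted \cite{ahs} proved that a generic perturbation of an $N$-body operator removes the embedded eigenvalues away from thresholds. Agmon, Herbst and Maad Sasane \cite{ahm} showed that, in favorable cases, a given embedded eigenvalue persists on a manifold of perturbations whose codimension is the multiplicity of the continuous spectrum. Neither result decides what happens in the family \eqref{helium}.

Friedrich and Wintgen \cite{fw} found a mechanism that needs no special potential: two closed channels can interfere so that a width vanishes at one value of a parameter. Yu and Lu \cite{yl1,yl2} recently gave existence proofs for this and a related mechanism in systems of coupled one-dimensional Schr\"odinger equations. For three particles with short-range forces, vanishing widths were found numerically by Happ and Naidon \cite{hn} and by Happ \cite{happ}. We know of no previous existence proof for a system of particles interacting by Coulomb forces alone.

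We show that such eigenvalues occur for \eqref{helium} itself. A function of $(x_1,x_2)$ is of type ${}^1S$, resp.\ ${}^3S$, if it is invariant under $O(3)$ and symmetric, resp.\ antisymmetric, under exchange. In both sectors the essential spectrum is all of $[-Z^2/2,\infty)$.

\begin{theorem}\label{intro-main}
Let $\alpha=(\sqrt{37}-5/4)^{1/2}$. There are $C>0$ and a sequence of charges
\[
Z_j=1+(C+o(1))\,e^{-\pi j/\alpha},\qquad j\to\infty,
\]
such that $\mathsf H_{Z_j}$ has a square integrable eigenfunction of type ${}^1S$ with eigenvalue in $(-Z_j^2/2,-Z_j^2/8)$. The same statement holds for ${}^3S$.
\end{theorem}

If the mass $M$ of the nucleus, measured in electron masses, is allowed to vary, then the charge can be an integer. The Hamiltonian $\mathsf H_{Z,M}$ and the sector ${}^3P^o$ are defined in Section \ref{background}.

\begin{theorem}\label{intro-integer}
Let
\[
\theta=\frac7{36}\exp\Big(2\sqrt2\arctan\frac1{\sqrt2}\Big)-1=0.1087\ldots.
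\]
For every sufficiently large $Z$ there is a mass $M=Z/\theta+O(1)$ such that the restriction of $\mathsf H_{Z,M}$ to the sector ${}^3P^o$ has an eigenvalue $-Z^2/4+O(Z)$. This eigenvalue lies in the interior of the essential spectrum of the restriction.
\end{theorem}

\begin{remark}
The nucleus in Theorem \ref{intro-main} need not be fixed. Theorem \ref{main} covers every $M\ge2$, and all smaller masses outside a sequence tending to $0$. It also gives one sequence of charges for each large Rydberg index, together with the asymptotics of the eigenvalues.
\end{remark}

\begin{remark}
Near $Z=1$ the repulsion is not small, and we cannot compute the couplings between the channels or show that they are nonzero. We prove instead that they are analytic in the charge and the energy \emph{at} the threshold, and we work with their first nonvanishing Taylor coefficients, of whatever order. Higher Taylor coefficients of generalized eigenfunctions were used in place of the first order Golden Rule by Petridis and Risager \cite{pr}, in the setting of hyperbolic surfaces.
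\end{remark}

\begin{remark}
The number $\alpha$ comes from the dipole matrix of Gailitis and Damburg \cite{gd}, and matching to Whittaker functions is the method of quantum defect theory \cite{seaton}. The ansatz $Af+Bf'$ in Section \ref{separation} is classical in asymptotic analysis \cite{olver}, and energy-dependent exponents appear in Cavagnero's treatment of long-range potentials \cite{cavagnero}. What we need, and prove, is a version for the full three-body problem that is analytic at the threshold and has exponentially small error.
\end{remark}

\begin{remark}
The theorems concern special values of the parameters. They make no claim about helium itself ($Z=2$), and the masses in Theorem \ref{intro-integer} are not those of real nuclei. We do not prove that the charges $Z_j$ are isolated among the charges with an embedded eigenvalue.
\end{remark}

Section \ref{background} contains an index computation that is used for both theorems. Theorem \ref{intro-main} is proved in Section \ref{near-one}, and Theorem \ref{intro-integer} in the last section.

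\section{Background and preliminaries}\label{background}
Let $0<M\le\infty$ and put
\[
\eta=\frac1{M+1},\qquad m=1-\eta,\qquad s=\sqrt{1-\eta^2},\qquad \gamma=\frac1Z .
\]
After removal of the center of mass the Hamiltonian of the atom is
\[
\mathsf H_{Z,M}=-\frac{\Delta_1+\Delta_2}{2m}-\frac{\nabla_1\cdot\nabla_2}M-\frac Z{\abs{x_1}}-\frac Z{\abs{x_2}}+\frac1{\abs{x_1-x_2}} .
\]
By a dilation it is unitarily equivalent to $\frac12mZ^2H$, where
\begin{equation}\label{scaled}
H=-\Delta_1-\Delta_2-2\eta\nabla_1\cdot\nabla_2-\frac2{\abs{x_1}}-\frac2{\abs{x_2}}+\frac{2\gamma}{\abs{x_1-x_2}} .
\end{equation}
This operator is self-adjoint on the Sobolev space $W^{2,2}(\R^6)$ and essentially self-adjoint on $C_c^\infty(\R^6)$. In the Jacobi coordinates $x=x_1$, $y=(x_2-\eta x_1)/s$ we have
\begin{equation}\label{jacobi}
H=h-\Delta_y+V,\qquad h=-\Delta_x-\frac2{\abs x},\qquad V=\frac{2\gamma}{\abs{sy-(1-\eta)x}}-\frac2{\abs{sy+\eta x}} .
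\end{equation}
The eigenvalues of $h$ are $-1/n^2$. We shall use the unnormalized eigenfunctions
\[
\phi_{1s}=e^{-\abs x},\qquad \phi_{2s}=(2-\abs x)e^{-\abs x/2},\qquad \phi_{2p}=x^{(3)}e^{-\abs x/2},
\]
where $x^{(3)}$ is the third coordinate of $x$. We write $X=(x,y)$ and $\jb X=(1+\abs X^2)^{1/2}$. The exchange of the electrons is an orthogonal transformation of $X$. We denote its action on functions by $\tau$.

Let $\cH_0\subset L^2(\R^6)$ consist of the $O(3)$-invariant functions. Let $\cH_1$ consist of the third components of the square integrable $O(3)$-equivariant maps $\R^6\to\R^3$. A superscript $\sigma=\pm1$ denotes the subspace where $\tau=\sigma$. The sectors ${}^1S$, ${}^3S$ and ${}^3P^o$ are $\cH_0^+$, $\cH_0^-$ and $\cH_1^-$. For $\gamma\ge0$ the essential spectrum of $H$ on each $\cH_\ell^\sigma$ is $[-1,\infty)$. One inclusion is the HVZ theorem \cite[Theorem XIII.17]{rs}, and the other follows from Weyl sequences of the form $(1+\sigma\tau)(\phi_{1s}(x)g(y))$.

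For $\delta>0$ we define the weighted spaces
\[
\cY_\ell=e^{-\delta\jb X}\cH_\ell,\qquad \cX_\ell=e^{-\delta\jb X}(\cH_\ell\cap W^{2,2}).
\]
Our spaces consist of real functions, and are complexified when we speak of holomorphic dependence on parameters. On the weighted spaces each channel that is open, or exactly at threshold, lowers the index by one. We begin with one channel.

\begin{lemma}\label{one-channel}
Let $k\ge0$, $\delta>0$, and let $Y$ be a spherical harmonic of degree $l\in\{0,1\}$. On functions of the form $r^{-1}u(r)Y(y/r)$, $r=\abs y$, the operator
\[
-\Delta_y-k^2:e^{-\delta\jb y}W^{2,2}(\R^3)\to e^{-\delta\jb y}L^2(\R^3)
\]
is Fredholm of index $-1$.
\end{lemma}
\begin{proof}
The radial equation is $-u''+(l(l+1)r^{-2}-k^2)u=v$. No nonzero solution of the homogeneous equation lies in $e^{-\delta r}L^2(1,\infty)$, so the operator is injective. Let $G(r,\cdot)$ be the homogeneous solution with Cauchy data $(0,1)$ at $r$. Then $\abs{G(r,t)}\le C(1+t-r)^2$ for $1\le r\le t$. By Young's inequality
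\[
u(r)=-\int_r^\infty G(r,t)v(t)\,dt
\]
is the unique solution in $e^{-\delta r}L^2(1,\infty)$. By variation of constants, it defines a function of class $W^{2,2}$ near $y=0$ exactly when $\int_0^\infty u_0v\,dr=0$, where $u_0$ is the regular homogeneous solution. In that case the function and its Laplacian are in the weighted $L^2$ space, so the function is in the weighted Sobolev space. Hence the range is a closed hyperplane.
\end{proof}

\begin{proposition}\label{index}
Fix $\gamma\ge0$, $\eta\in[0,1)$ and $\sigma=\pm1$. For all sufficiently small $\delta>0$,
\begin{enumerate}
\item $H+\frac14:\cX_0^\sigma\to\cY_0^\sigma$ is Fredholm of index $-3$,
\item $H+\frac12:\cX_1^\sigma\to\cY_1^\sigma$ is Fredholm of index $-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E=-1/4$, resp.\ $E=-1/2$, and drop the subscript $\ell$. Let $P$ be the spectral projection of $h$ for $(-\infty,E]$, acting in the variable $x$, and let $P'=\tau P\tau$. For $\delta<1/4$ the operator $e^{\jb x/4}Pe^{\jb x/4}$ is bounded on $\cX$ and on $\cY$. Multiplication by $e^{-\jb x/4}V$ or by $e^{-(\jb{x_1}+\jb{x_2})/4}$ is compact from $\cX$ to $\cY$, being a norm limit of multiplications by bounded functions of compact support. Therefore
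\begin{equation}\label{compact}
VP,\quad PP',\quad P'P:\cX\to\cY\quad\text{are compact.}
\end{equation}

We first show that $\hat T=H-E+P+P':\cX^\sigma\to\cY^\sigma$ has index $0$. We have $h+P\ge E'$, where $E'>E$ is the next eigenvalue of $h$. Choose smooth $j_1,j_2$ with $j_1^2+j_2^2=1$ such that, for $\abs X\ge1$, $j_i$ is homogeneous of degree $0$ and equals $1$ in a conic neighborhood of $\{x_i=0\}$. The operators $\abs{\nabla j_i}^2$, $(1-j_i^2)/\abs{x_i}$, $P(1-j_1)$ and $P'(1-j_2)$ are compact from $W^{2,2}$ to $L^2$. Let $u_n$ be normalized in $L^2$ and tend weakly to $0$ in $W^{2,2}$. We drop the repulsion and use the IMS localization formula to get
\[
\jb{u_n,\hat Tu_n}\ge (E'-E)(\norm{j_1u_n}^2+\norm{j_2u_n}^2)-o(1)=E'-E-o(1).
\]
So $0$ is not in the essential spectrum of the self-adjoint operator $\hat T$, and $\hat T$ is Fredholm of index $0$ when $\delta=0$. Since $e^{\delta\jb X}\hat Te^{-\delta\jb X}\to\hat T$ in norm as a map $W^{2,2}\to L^2$, the same holds for small $\delta$.

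Next consider $T_1=h-\Delta_y-E:P\cX\to P\cY$. It is a direct sum of operators as in Lemma \ref{one-channel}. In case (1) there are three summands, from $1s$, $2s$ and $2p$, with $(l,k^2)=(0,\frac34)$, $(0,0)$ and $(1,0)$. In case (2) there is one, with $(l,k^2)=(1,\frac12)$. So $T_1$ has index $-3$, resp.\ $-1$. Moreover $T_1+1$ is invertible, because $1-k^2\ge1/4>\delta^2$.

Define $J=1+\sigma\tau:P\cX\to\cX^\sigma$ and $G=(T_1+1)^{-1}P:\cX^\sigma\to P\cX$. On $\cX^\sigma$ we have $P+P'=JP$. By \eqref{compact}, modulo compact operators $P\cX\to\cY$, we have $\hat TJ\equiv J(T_1+1)$ and $PJ\equiv1$. It follows that
\[
\hat T(1-JG)\equiv H-E,\qquad 1-GJ\equiv(T_1+1)^{-1}T_1
\]
modulo compact operators. Finally, $1-JG$ and $1-GJ$ are the two Schur complements of $\left(\begin{smallmatrix}1&J\\G&1\end{smallmatrix}\right)$. So they are Fredholm together and have the same index.
\end{proof}

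We also need some standard facts about the equation
\begin{equation}\label{model}
f''=Qf,\qquad Q=\frac\lambda{r^2}-\frac{2q}r+\zeta,\qquad\lambda=\mu^2-\frac14,
\end{equation}
see \cite[\S\S13.14, 13.19]{dlmf}. If $2\mu\notin\Z$, it has the basis of solutions $f_{\pm\mu}=r^{1/2\pm\mu}(1+O(r))$, which is holomorphic in $(\mu,q,\zeta)$. Suppose that $\zeta=\kappa^2$ and $q=\nu\kappa$ with $\kappa>0$. In terms of Whittaker functions, $f_\mu=(2\kappa)^{-1/2-\mu}M_{\nu,\mu}(2\kappa r)$. The decaying solution $f=W_{\nu,\mu}(2\kappa r)$ satisfies
\begin{equation}\label{whittaker}
f\sim(2\kappa r)^\nu e^{-\kappa r},\qquad f'\sim-\kappa f,\qquad r\to\infty.
\end{equation}
We have $W_{\nu,\mu}=W_{\nu,-\mu}$, and the Wronskian of $M_{\nu,\mu}$ and $W_{\nu,\mu}$ equals $-\Gamma(1+2\mu)/\Gamma(\frac12+\mu-\nu)$. Hence $c_+f_\mu+c_-f_{-\mu}$ is a multiple of the decaying solution if and only if
\begin{equation}\label{jost}
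c_+\cJ(\mu)+c_-\cJ(-\mu)=0,\qquad \cJ(\mu)=(2\kappa)^{-\mu}\frac{\Gamma(1+2\mu)}{\Gamma(\frac12+\mu-\nu)} .
\end{equation}

\section{Embedded eigenvalues for charges close to one}\label{near-one}

\subsection{Main statements}
In this section $M$ and $\sigma$ are fixed, and we work in $\cH_0^\sigma$. Put
\[
d=\frac6{s^2},\qquad \alpha=\Big(\sqrt{1+d^2}-\frac54\Big)^{1/2},\qquad \beta=\Big(\sqrt{1+d^2}+\frac54\Big)^{1/2}.
\]

\begin{theorem}\label{main}
Assume that $2\beta\notin\Z$. There are a sign $\pm$ and an integer $n_0$ with the following property. For every integer $n\ge n_0$ there are $C_n>0$ and sequences
\[
Z_j=1+(C_n+o(1))\,e^{-\pi j/\alpha},\qquad \nu_j\to n+\tfrac12\pm\beta,
\]
such that, for all large $j$, the operator $\mathsf H_{Z_j,M}$ has an eigenfunction in $\cH_0^\sigma$ with eigenvalue
\begin{equation}\label{eigenvalue}
-\frac{mZ_j^2}8-\frac m{s^2}\,\frac{(Z_j-1)^2}{2\nu_j^2} .
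\end{equation}
\end{theorem}

For $2\le M\le\infty$ we have $6\le d\le27/4$, so that $29<4\beta^2<33$ and the assumption holds. In particular Theorem \ref{intro-main} is a consequence of the case $M=\infty$. Since $\beta$ increases to $\infty$ as $M$ decreases to $0$, the excluded masses form a sequence tending to $0$.

We use the parameters $q$ and $\zeta$ defined by
\[
\gamma=1-sq,\qquad E=-\tfrac14-\zeta .
\]
So $(q,\zeta)=(0,0)$ is the second threshold of the ion with $Z=1$.

\subsection{Two closed channels and two parameters}
The following picture explains the statement, but it is not part of the proof. Near the second threshold there are three relevant channels. One is open, with the inner electron in the state $1s$. In the other two the outer electron sees the Coulomb potential $-2q/r$ and an inverse square potential, which is strongly attractive in one channel and repulsive in the other. A solution of $H\psi=E\psi$ has no open component if two linear conditions hold, and this leaves one solution out of three. We want this solution to decay in both closed channels. In the repulsive channel this fixes $\nu=q/\sqrt\zeta$. In the attractive channel the solutions oscillate like $r^{1/2\pm i\alpha}$, so the condition is asymptotically periodic in $\log\zeta$. It should therefore hold infinitely often.

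The difficulty is that the channels are coupled by terms that decay only like powers of $r$. At distance $1/\sqrt\zeta$ these terms can be much larger than the oscillating component that we have to follow. So they must be removed to all orders.

\subsection{Separation of the closed channels}\label{separation}
An $O(3)$-invariant function $\psi$ is determined by $\varphi(r,x)=r\psi(x,re_3)$, which is axially symmetric in $x$. Its squared norm is a constant multiple of $\int_0^\infty\norm{\varphi(r,\cdot)}^2dr$. On invariant functions the squared angular momenta in $y$ and in $x$ agree. We denote the latter by $\Lambda$. We expand $V$ in Legendre polynomials $\mathsf P_l$ and find that, for $sr>\abs x$, the operator $H-E$ acts on $\varphi$ as $-\partial_r^2+Q+\cV$. Here $Q$ is given by \eqref{model}, $\lambda$ is at our disposal, and
\begin{gather*}
\cV=h+\frac14+\frac{\Lambda-\lambda}{r^2}+\sum_{l\ge1}\frac{g_l(x)}{r^{l+1}},\\
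g_l(x)=2s^{-l-1}\big(\gamma(1-\eta)^l-(-\eta)^l\big)\abs x^l\,\mathsf P_l(x^{(3)}/\abs x).
\end{gather*}
For $\abs q\le1$ we have $\abs{g_l}\le6s^{-l-1}\abs x^l$.

Let $\Pi$ be the orthogonal projection onto the span of $\phi_{2s}$ and $\phi_{2p}$. This span is the kernel of $h+\frac14$ on axially symmetric functions. The matrix element of $x^{(3)}$ between the two normalized functions is $-3$. So at $q=0$
\[
D:=\Pi(\Lambda+g_1)\Pi=\begin{pmatrix}0&-d\\-d&2\end{pmatrix}.
\]
Let $v_1,v_2$ be real orthonormal eigenvectors of $D$ for the eigenvalues $(i\alpha)^2-\frac14$ and $\beta^2-\frac14$.

Let $f$ solve \eqref{model}, let $A,B$ be functions of $(r,x)$, and let a prime denote $\partial_r$. A direct computation gives
\begin{equation}\label{gauge}
(-\partial_r^2+Q+\cV)(Af+Bf')=Ff+Gf',
\end{equation}
where $(F,G)=\cL(\lambda,q,\zeta)(A,B)$ is defined by
\begin{equation}\label{system}
F=-A''-2QB'-Q'B+\cV A,\qquad G=-B''-2A'+\cV B .
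\end{equation}
We shall solve $F=G=0$ in a Banach space of formal series in $1/r$.

For small $\e,\rho>0$ put $w_j(x)=e^{2\e\jb x}(j+\e\jb x)^{-j}$. For $k=0,2$ let $\fB^k$ be the space of formal series $F=\sum_{j\ge0}F_j(x)r^{-j}$ with axially symmetric coefficients and
\[
\norm F_k=\sum_{j\ge0}\rho^j\sum_{\abs a\le k}\norm{w_j\partial_x^aF_j}_{L^2(\R^3)}<\infty .
\]
We set $\omega_j=\rho^jj^{-j}$ and $\omega_0=1$, so that $\omega_{j+1}\asymp\rho\,\omega_j/(j+1)$.

\begin{lemma}\label{series}
One can fix $\e\in(0,1/20)$ so that the following hold, with constants independent of $\rho\in(0,1)$.
\begin{enumerate}
\item $\Pi:\fB^0\to\fB^2$ is bounded, and on its range both norms are equivalent to $\sum\omega_j\norm{F_j}$. With $\Pi^\perp=1-\Pi$, the operator $h+\frac14:\Pi^\perp\fB^2\to\Pi^\perp\fB^0$ is bounded and has a bounded inverse.
\item $\partial_r$ has norm at most $\rho$ on $\fB^k$. For $0\le l\le p$, multiplication by $\jb x^lr^{-p}$ has norm at most $\rho^p\e^{-l}$ on $\fB^0$. The operator $r^{-2}\Lambda:\fB^2\to\fB^0$ has norm $O(\rho^2)$.
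\end{enumerate}
\end{lemma}
\begin{proof}
Uniformly in $j$ we have $\abs{\nabla\log w_j}\le3\e$, $\abs{\nabla^2\log w_j}\le C\e$ and $w_j(0)\asymp j^{-j}$. The assertions about $\Pi$ follow from the decay of $\phi_{2s}$ and $\phi_{2p}$. On axially symmetric functions $h+\frac14+\Pi:W^{2,2}\to L^2$ is invertible. Conjugation by $w_j$ changes it by $O(\e)$ in norm, uniformly in $j$. This proves (1) for small $\e$.

For (2) use $w_{j+p}\le(j+p+\e\jb x)^{-p}w_j$ and $\abs{\Lambda u}\le C(\abs x^2\abs{\nabla^2u}+\abs x\abs{\nabla u})$.
\end{proof}

\begin{proposition}\label{formal}
Assume that $2\beta\notin\Z$. If $\rho$ is small enough, then for $i=1,2$ there are holomorphic functions $\lambda_i(q,\zeta)\in\C$ and $A^i(q,\zeta),B^i(q,\zeta)\in\fB^2$, defined near $(0,0)$ and real for real arguments, such that
\[
\cL(\lambda_i,q,\zeta)(A^i,B^i)=0 .
\]
At $(0,0)$ we have $A^i_0=v_i$ and $Dv_i=\lambda_iv_i$.
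\end{proposition}
\begin{proof}
Write $v=v_i$, let $\lambda=\mu^2-\frac14$ be its eigenvalue, and let $\cL_0=\cL(\lambda,0,0)$. For a pair $U=(A,B)$ put $\abs U=\norm A+\rho\norm B$, with the norm of $\fB^2$ in the domain and that of $\fB^0$ in the target. Write
\[
\cL_0=(h+\tfrac14)+\cE+\cR,
\]
where $\cR$ is multiplication by $\sum_{l\ge2}g_lr^{-l-1}$. By Lemma \ref{series}, for $\rho\le s\e/2$ the operator norms satisfy
\begin{equation}\label{sizes}
\cE=O(\rho^2),\qquad\partial_\lambda\cL=O(\rho^2),\qquad\cR=O(\rho^3).
\end{equation}
Let $\mathfrak U$ be the space of pairs $U=(A,B)\in(\fB^2)^2$ with $\jb{A_0,v}=0$. Let $\mathfrak W$ be the space of pairs $W=(F,G)\in(\fB^0)^2$ with $\Pi F_j=\Pi G_j=0$ for $j=0,1$. We give them the norms
\[
\abs{\Pi U}+\rho^{-1}\abs{\Pi^\perp U},\qquad \rho^{-2}\abs{\Pi W}+\rho^{-1}\abs{\Pi^\perp W} .
\]
The derivative of any series starts at order $r^{-2}$. Hence \eqref{system} shows that $\cL$ maps $(\fB^2)^2$ boundedly into $\mathfrak W$ for all values of its three parameters. Its dependence on them is affine.

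\emph{Step 1.} We claim that
\[
\mathcal P(U,t)=(h+\tfrac14)\Pi^\perp U+\Pi\cE\Pi U-t\,(vr^{-2},0)
\]
is an isomorphism $\mathfrak U\times\C\to\mathfrak W$ whose inverse is bounded uniformly in $\rho$. For the $\Pi^\perp$ component this is Lemma \ref{series}. In the $\Pi$ component the first equation is $F_2=(D-\lambda)A_0-tv$. It determines $A_0\perp v$ and $t$, with bound $C\norm{F_2}$. The other equations decouple along the eigenvectors of $D$. For the eigenvalue $\lambda'=\mu'^2-\frac14$ and $j\ge1$ they read
\[
\begin{pmatrix}F_{j+2}\\G_{j+1}\end{pmatrix}=
\begin{pmatrix}\lambda'-\lambda-j(j+1)&2\lambda j\\2j&\lambda'-\lambda-j(j-1)\end{pmatrix}
\begin{pmatrix}A_j\\B_{j-1}\end{pmatrix}.
\]
The determinant is
\[
\big(\mu'^2-(\mu+j)^2\big)\big(\mu'^2-(\mu-j)^2\big).
\]
If $\lambda'=\lambda$, it equals $j^2(j^2-4\mu^2)$, which is nonzero because $2\mu\notin\Z$. If $\lambda'\ne\lambda$, then one of $\mu,\mu'$ is real and the other is not, so it is again nonzero. The diagonal entries of the inverse matrix are $O(j^{-2})$, and the other two are $O(j^{-3})$. Therefore
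\[
\norm{A_j}+j\norm{B_{j-1}}\le C\big(j^{-2}\norm{F_{j+2}}+j^{-1}\norm{G_{j+1}}\big).
\]
We multiply by $\omega_j$ and obtain
\[
\omega_j\norm{A_j}+\rho\,\omega_{j-1}\norm{B_{j-1}}\le C\rho^{-2}\big(\omega_{j+2}\norm{F_{j+2}}+\rho\,\omega_{j+1}\norm{G_{j+1}}\big).
\]
Summation over $j$ proves the claim.

\emph{Step 2.} The difference
\[
\cL_0U-\mathcal P(U,0)=\Pi\cE\Pi^\perp U+\Pi^\perp\cE U+\cR U
\]
has norm $O(\rho)$ as a map $\mathfrak U\to\mathfrak W$, by \eqref{sizes}. Let $\mathbf v=(v,0)$. Since $(h+\frac14)v=0$ and $\Pi\cE\mathbf v=0$, we also have $\cL_0\mathbf v=O(\rho)$ in $\mathfrak W$. For small $\rho$ a Neumann series now gives $(U^*,t^*)=O(\rho)$ in $\mathfrak U\times\C$ with
\[
\cL_0(\mathbf v+U^*)=t^*(vr^{-2},0).
\]
Let $A_0$ be the constant coefficient of the first component of $\mathbf v+U^*$. The coefficient of $r^0$ in this equation gives $A_0\in\ran\Pi$. Then the coefficient of $r^{-2}$ gives $(D-\lambda)A_0=t^*v$. As $D$ is symmetric and $\jb{A_0,v}=1$, we get $t^*=0$ and $A_0=v$.

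\emph{Step 3.} The holomorphic map
\[
(U,t,q,\zeta)\mapsto\cL(\lambda+t,q,\zeta)(\mathbf v+U)\in\mathfrak W
\]
vanishes at $(U^*,0,0,0)$. We have $(\partial_\lambda\cL)\mathbf v=-(vr^{-2},0)$, and $(\partial_\lambda\cL)U^*=O(\rho)$ in $\mathfrak W$ by \eqref{sizes}. So the derivative in $(U,t)$ at this point is $\mathcal P+O(\rho)$. We fix $\rho$ so small that it is invertible, and apply the implicit function theorem. By uniqueness the solution is real for real $(q,\zeta)$.
\end{proof}

\subsection{An analytic family of generalized eigenfunctions}
The series in Proposition \ref{formal} need not converge. We sum them with cutoffs that do not depend on $(q,\zeta)$, which preserves analyticity. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $K=\max(3/\rho,4/s)$, and for $F\in\fB^0$ define the locally finite sum
\[
\widetilde F(r,x)=\sum_{j\ge0}\chi_jF_j(x)r^{-j},\qquad \chi_j=\chi\Big(\frac r{K(j+\jb x)}\Big).
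\]
It is supported in $r\ge K\jb x$, where the multipole expansion of $V$ converges.

\begin{lemma}\label{summation}
Let $F\in\fB^2$. Then $\widetilde F(r,\cdot)$ is bounded in $L^2(\R^3)$ and tends to $F_0$ as $r\to\infty$. Let $T$ be one of $\partial_r$, $\partial_r^2$, $h$, $r^{-2}\Lambda$, or multiplication by a series $\sum_{p\ge0}a_p(x)r^{-p}$ with axially symmetric coefficients satisfying $\abs{a_p}\le C(\jb x/s)^p$. Then
\[
\big\lVert(T\widetilde F-\widetilde{TF})(r,\cdot)\big\rVert_{L^2(\R^3)}\le C_T\,e^{-\e r/K}\norm F_2 .
\]
\end{lemma}
\begin{proof}
On the support of $\chi_j$ we have $r\ge K(j+\jb x)$. Since $K\rho\ge3$, this gives
\begin{equation}\label{support-bound}
r^{-j}\le\rho^jw_j(x)\,e^{-2\e(j+\jb x)} .
\end{equation}
The first assertion follows by dominated convergence.

Every term of $T\widetilde F-\widetilde{TF}$ contains either a factor $\chi_j-\chi_{j+p}$ or a derivative of $\chi_j$. In the second case put $p=0$. These factors are uniformly bounded, and they are supported where
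\[
K(j+\jb x)\le r\le2K(j+p+\jb x).
\]
On this set \eqref{support-bound} gives $r^{-j}\le\rho^jw_je^{2\e p}e^{-\e r/K}$. Summing over $j$ proves the claim for $\partial_r$, $\partial_r^2$ and $h$. For $r^{-2}\Lambda$ we take $p=2$, and use that $\Lambda$ commutes with $\chi_j$ and that $\jb x\le r$. For the multiplication operator we also sum over $p$, using $\abs{a_p}r^{-p}\le C(sK)^{-p}\le C4^{-p}$.
\end{proof}

From now on we fix $\delta\le\min(\e/(4K),s/16)$ so small that Proposition \ref{index}(1) holds for $\gamma=1$. Let $\mu_i(q,\zeta)=(\lambda_i+\frac14)^{1/2}$, with $\mu_1(0,0)=i\alpha$ and $\mu_2(0,0)=\beta$. For real parameters $\mu_1$ is purely imaginary and $\mu_2$ is real. If $f$ solves \eqref{model} with $\lambda=\lambda_i$, we let $\Psi_i[f]$ be the $O(3)$-invariant function with
\[
\Psi_i[f](x,re_3)=r^{-1}\big(\widetilde{A^i}f+\widetilde{B^i}f'\big)(r,x).
\]
It belongs to $W^{2,2}_{\mathrm{loc}}(\R^6)$.

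\begin{proposition}\label{family}
There are real analytic functions $a(q,\zeta)\in\C$, $b_\pm(q,\zeta)\in\R$ and $u(q,\zeta)\in\cX_0^\sigma$, defined near $(0,0)\in\R^2$, with the following properties.
\begin{enumerate}
\item Put $f_1=\Re(af_{\mu_1})$ and $f_2=b_+f_{\mu_2}+b_-f_{-\mu_2}$. Then
\begin{equation}\label{psi}
\psi=(1+\sigma\tau)\big(\Psi_1[f_1]+\Psi_2[f_2]\big)+u
\end{equation}
satisfies $H\psi=E\psi$ on $\R^6$.
\item At least one of $a,b_+,b_-$ does not vanish identically.
\end{enumerate}
\end{proposition}
\begin{proof}
For small complex $(q,\zeta)$ and large $r$ we have $\abs Q\le\delta^2$. By Gronwall's inequality the solutions $f=f_{\pm\mu_i}$ satisfy $\abs f+\abs{f'}\le Ce^{\delta r}$ for $r\ge1$, uniformly in the parameters. By Proposition \ref{formal} and Lemma \ref{summation}, both components of $\cL(\widetilde{A^i},\widetilde{B^i})$ are $O(e^{-4\delta r})$ in $L^2(\R^3)$. They depend holomorphically on $(q,\zeta)$, and $\jb X\le2r$ on their support. So \eqref{gauge} shows that $(H-E)\Psi_i[f_{\pm\mu_i}]$ is a holomorphic function of $(q,\zeta)$ with values in $\cY_0$.

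Now regard $(a,b_+,b_-,u)\in\R^4\times\cX_0^\sigma$ as unknowns. The map that sends them to $(H-E)\psi\in\cY_0^\sigma$ is real linear, bounded, and analytic in $(q,\zeta)$. By Proposition \ref{index} it is Fredholm of index $4-3=1$ at $(0,0)$. Lyapunov--Schmidt reduction identifies its kernel, analytically near $(0,0)$, with the kernel of a real analytic matrix that has one more column than rows. Such a matrix has a nonzero null vector over the field of quotients of analytic germs. We clear denominators and obtain an analytic solution $(a,b_+,b_-,u)$ that is not identically zero. This proves (1).

Suppose that $a,b_+,b_-$ all vanish identically. Then $u$ is an eigenfunction of $H$ on an open set of parameters. For some fixed $q$ the self-adjoint operator $H$ then has an interval of eigenvalues, which is impossible in a separable space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
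We set $q=\nu\kappa$ and $\zeta=\kappa^2$, and let $\kappa\downarrow0$ with $\nu$ in a compact set. By \eqref{jost}, $f_1$ and $f_2$ are both multiples of the decaying solutions if and only if
\begin{equation}\label{conditions}
\Theta_1:=\Re\big(a\cJ(\mu_1)\big)=0,\qquad\Theta_2:=b_+\cJ(\mu_2)+b_-\cJ(-\mu_2)=0 .
\end{equation}

Let $g=\sum g_{kl}q^k\zeta^l$ be a nonzero analytic germ, and let $o_g$ be the least value of $k+2l$ with $g_{kl}\ne0$. Then
\begin{equation}\label{leading}
g(\nu\kappa,\kappa^2)=\kappa^{o_g}\big(p_g(\nu)+O(\kappa)\big),\qquad p_g(\nu)=\sum_{k+2l=o_g}g_{kl}\nu^k,
\end{equation}
and $p_g$ is a nonzero polynomial. Also $\mu_i=\mu_i(0,0)+O(\kappa)$, so that $\kappa^{\pm\mu_i}=\kappa^{\pm\mu_i(0,0)}(1+o(1))$.

Assume first that $a\not\equiv0$ and $(b_+,b_-)\not\equiv0$. Then, locally uniformly in $\nu$,
\begin{equation}\label{theta1}
\kappa^{-o_a}\Theta_1=\Re\big(c(\nu)\kappa^{-i\alpha}\big)+o(1),\qquad c(\nu)=\frac{2^{-i\alpha}\Gamma(1+2i\alpha)\,p_a(\nu)}{\Gamma(\frac12+i\alpha-\nu)} .
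\end{equation}
The two terms of $\Theta_2$ carry the powers $\kappa^{e_+}$ and $\kappa^{e_-}$, where $e_\pm=o_{b_\pm}\mp\beta$, and $e_\pm=\infty$ if $b_\pm\equiv0$. These exponents are different because $2\beta\notin\Z$. We choose the sign $\pm$ that gives the smaller one, and obtain
\begin{equation}\label{theta2}
\kappa^{-e_\pm}\Theta_2=c_0(\nu)+o(1),\qquad c_0(\nu)=\frac{2^{\mp\beta}\Gamma(1\pm2\beta)\,p_{b_\pm}(\nu)}{\Gamma(\frac12\pm\beta-\nu)} .
\end{equation}
Choose $n_0\ge0$ so that, for every $n\ge n_0$, the number $\nu_*=n+\frac12\pm\beta$ is positive and is not a root of $p_g$ for any nonzero germ $g$ among $a,b_+,b_-$. Fix such an $n$. Then $c_0$ has a simple zero at $\nu_*$, and $c(\nu_*)\ne0$. Choose $t_*\in\R$ with $\Re(c(\nu_*)e^{i\alpha t_*})=0$. Consider the continuous maps
\[
\Xi_j(\nu,t)=\big((-1)^j\kappa^{-o_a}\Theta_1,\ \kappa^{-e_\pm}\Theta_2\big),\qquad\kappa=e^{-t-\pi j/\alpha}.
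\]
By \eqref{theta1} and \eqref{theta2} they converge, uniformly near $(\nu_*,t_*)$, to
\[
\Xi(\nu,t)=\big(\Re(c(\nu)e^{i\alpha t}),\ c_0(\nu)\big).
\]
This map vanishes at $(\nu_*,t_*)$. Its Jacobian there has absolute value $\alpha\abs{c(\nu_*)c_0'(\nu_*)}\ne0$. By stability of the Brouwer degree, $\Xi_j$ has for large $j$ a zero $(\nu_j,t_j)$, and these zeros can be chosen to converge to $(\nu_*,t_*)$.

In the remaining cases one of the equations \eqref{conditions} holds identically. If $a\equiv0$, we take $t_*=0$ and replace the first component of $\Xi_j$ by $t$. If $b_+\equiv b_-\equiv0$, we take the sign $+$ and replace the second component by $\nu-\nu_*$. The conclusion is the same.

So in all cases \eqref{conditions} holds at $\nu=\nu_j$, $\kappa=\kappa_j=e^{-t_j-\pi j/\alpha}$. At this point $f_i=c_iW_{\nu,\mu_i}(2\kappa r)$ for some constants $c_1,c_2$. For large $j$ they are not both zero, by Proposition \ref{family}(2), \eqref{leading} and the choice of $\nu_*$. The function $\psi$ in \eqref{psi} is now square integrable and solves $H\psi=E\psi$ in the sense of distributions. By essential self-adjointness it lies in the domain of $H$.

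It remains to see that $\psi\ne0$. On the support of $\tau\Psi_i[f_i]$ we have $\abs{x_2}\le s\abs X/4$. Since $\abs X\le2(\abs{x_1}+\abs{x_2})/s$, this gives $\abs x\ge sr/4$. Hence $r\Pi\tau\Psi_i[f_i]$, evaluated at $y=re_3$, lies in $e^{-\delta r}L^2(dr)$. So does $r\Pi u$. If $\psi$ were zero, the same would be true of
\[
\sum_i\Pi\big(\widetilde{A^i}f_i+\widetilde{B^i}f_i'\big)=(2\kappa r)^\nu e^{-\kappa r}\Big(\sum_ic_i\,\Pi(A_0^i-\kappa B_0^i)+o(1)\Big),\qquad r\to\infty .
\]
Here we have used \eqref{whittaker} and Lemma \ref{summation}. For large $j$ the vectors $\Pi(A_0^i-\kappa B_0^i)$ are close to $v_1$ and $v_2$, so they are independent and the leading coefficient is nonzero. Since $\kappa<\delta$ for large $j$, this is a contradiction.

Finally, $Z_j=(1-s\nu_j\kappa_j)^{-1}$ has the stated asymptotics with $C_n=s\nu_*e^{-t_*}$. The eigenvalue of $\mathsf H_{Z_j,M}$ is $\frac12mZ_j^2(-\frac14-\kappa_j^2)$, which equals \eqref{eigenvalue}.
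\end{proof}

\section{Can the charge be an integer?}\label{integer}
We now prove Theorem \ref{intro-integer}. For large $Z$ and $M$ there are two small perturbations, the repulsion and the recoil of the nucleus. We write \eqref{scaled} as
\[
H=H_0+\gamma W+\eta N,\qquad W=\frac2{\abs{x_1-x_2}},\qquad N=-2\nabla_1\cdot\nabla_2 .
\]
We use the spaces $\cX=\cX_1^-$ and $\cY=\cY_1^-$ belonging to $\eta=0$, with $\delta$ as in Proposition \ref{index}(2) for $H_0$. Both $W$ and $N$ are bounded from $\cX$ to $\cY$.

The only solution of $n_1^{-2}+n_2^{-2}=1/2$ in positive integers is $n_1=n_2=2$. So the kernel of $H_0+\frac12$ in $\cX$ is spanned by
\[
\psi_0=\phi_{2s}(x_1)\phi_{2p}(x_2)-\phi_{2p}(x_1)\phi_{2s}(x_2).
\]
In this section $r$ and $\vartheta$ are the radius and the polar angle in $\R^3$. Let $\xi$ be the solution of
\[
\xi''=\Big(\frac2{r^2}-\frac2r-\frac12\Big)\xi,\qquad \xi\sim r^2\quad(r\to0).
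\]
It is bounded. Put $\phi_c=r^{-1}\xi(r)\cos\vartheta$ and $\Phi=\phi_{1s}(x_1)\phi_c(x_2)$. Then $h\phi_c=\frac12\phi_c$ and $(H_0+\frac12)\Phi=0$. The two first order decay amplitudes turn out to have opposite signs.

\begin{lemma}\label{amplitudes}
We have $\jb{\Phi,N\psi_0}\ne0$ and $\jb{\Phi,W\psi_0}=-\theta\jb{\Phi,N\psi_0}$.
\end{lemma}
\begin{proof}
Let $I_n(a)=\int_0^\infty\xi(r)r^ne^{-ar}dr$ and $I=I_1$. Integration by parts gives, for $n\ge1$,
\begin{equation}\label{recursion}
(a^2+\tfrac12)I_n=(2an-2)I_{n-1}+(2-n(n-1))I_{n-2}.
\end{equation}
Since $I_2=-I'$, the case $n=2$ is a differential equation for $I$. Its solution is
\[
I(a)=C(a^2+\tfrac12)^{-2}\exp\big(2\sqrt2\arctan(\sqrt2a)\big),
\]
and $C\ne0$ because $\xi\not\equiv0$. From $\arctan(2\sqrt2)=2\arctan(1/\sqrt2)$ we get
\begin{equation}\label{ratio}
7I(2)/I(\tfrac12)-1=\theta .
\end{equation}
At $a=\frac12$, \eqref{recursion} gives $2I_{-1}-I_0=\frac34I$ and $I_2=0$. At $a=2$ it gives $I_{-1}+I_0=\frac94I$, $I_2=\frac43I$ and $I_3=\frac{56}{27}I$.

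Only the second term of $\psi_0$ contributes to the amplitude of $N$. We have
\[
\jb{\phi_{1s},\partial_3\phi_{2p}}=\frac{4\pi}3\cdot\frac{32}{27},\qquad
\jb{\phi_c,\partial_3\phi_{2s}}=\frac{4\pi}3\big(\tfrac12I_2-2I\big)(\tfrac12)=-\frac{8\pi}3I(\tfrac12).
\]
The amplitude is twice the product of these two numbers, so
\begin{equation}\label{recoil}
\jb{\Phi,N\psi_0}=-\frac{2048\pi^2}{243}I(\tfrac12).
\end{equation}
For $W$ we use the Newton potentials
\begin{align*}
(\phi_{1s}\phi_{2s})*\frac1r&=\frac{16\pi}{27}(2+3r)e^{-3r/2},\\
(\phi_{1s}\phi_{2p})*\frac1r&=\frac{1024\pi}{243}\Big(\frac1{r^2}-\Big(\frac1{r^2}+\frac3{2r}+\frac98+\frac{27r}{64}\Big)e^{-3r/2}\Big)\cos\vartheta .
\end{align*}
We integrate them against $\phi_c\phi_{2p}$ and $\phi_c\phi_{2s}$ respectively, and find
\begin{align*}
\frac3{32\pi^2}\jb{\Phi,W\psi_0}&=\frac4{27}(2I_2+3I_3)(2)-\frac{256}{243}(2I_{-1}-I_0)(\tfrac12)\\
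&\qquad+\frac{512}{243}\Big(I_{-1}+I_0+\frac38I_1-\frac9{64}I_2-\frac{27}{128}I_3\Big)(2)\\
&=\frac{320I(2)-192I(\frac12)+1024I(2)}{243} .
\end{align*}
Hence $\jb{\Phi,W\psi_0}=\frac{2048\pi^2}{243}\big(7I(2)-I(\frac12)\big)$. The lemma follows from \eqref{ratio} and \eqref{recoil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-integer}]
We use the implicit function theorem, much as in the persistence theory of \cite{ahm}. By Proposition \ref{index}(2) the range of $H_0+\frac12:\cX\to\cY$ has codimension $2$. It is annihilated by $\psi_0$ and by $\Phi$. Since $\jb{\Phi,\psi_0}=0$ and $\jb{\Phi,N\psi_0}\ne0$, the functions $\psi_0$ and $N\psi_0$ span a complement of the range. Consider the equation
\[
(H_0+\gamma W+\eta N-E)(\psi_0+u)=0,\qquad u\in\cX,\quad\jb{u,\psi_0}=0 .
\]
It holds at $(u,E,\eta,\gamma)=(0,-\frac12,0,0)$. The derivative in $(u,E,\eta)$ at this point is
\[
(\dot u,\dot E,\dot\eta)\mapsto(H_0+\tfrac12)\dot u-\dot E\psi_0+\dot\eta N\psi_0,
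\]
which is an isomorphism onto $\cY$. So for small $\gamma$ there is a real analytic solution $u(\gamma)$, $E(\gamma)$, $\eta(\gamma)$. We differentiate at $\gamma=0$ and pair with $\Phi$. Lemma \ref{amplitudes} gives $\eta'(0)=\theta$. This is positive, since $2\sqrt2\arctan(1/\sqrt2)>1.7>\log(36/7)$.

Consequently $\eta(1/Z)\in(0,1)$ for large $Z$, and it corresponds to the mass $M=\eta(1/Z)^{-1}-1=Z/\theta+O(1)$. The function $\psi_0+u(1/Z)$ is a nonzero eigenfunction of $H$ in $\cH_1^-$. Its eigenvalue $-\frac12+O(1/Z)$ lies in the interior of $[-1,\infty)$. Multiplication by $\frac12mZ^2$ gives the eigenvalue $-Z^2/4+O(Z)$ of $\mathsf H_{Z,M}$.
\end{proof}

\end{document}
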